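\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
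\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Spec}{Spec}

\title[Points of fixed degree and bounded ample height]{Counting points of fixed degree and bounded ample height in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G50, 11D45, 14C05.}
\keywords{Heights, algebraic points, Hilbert scheme, Manin's conjecture}

\begin{document}

\begin{abstract}
We prove the asymptotic formula of Batyrev, Manin and Tschinkel, with a power saving, for the Hilbert scheme of $e$ points in the projective plane, for every $e$, every number field and every ample line bundle. One step relies on the recent uniform Bombieri--Lang theorem.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$, put $m=[k:\Q]$, and let $e\geq 2$. This article is about the number of points $\boldsymbol\beta\in\PP^2(\overline k)$ of degree $e$ over $k$ and bounded height.

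For the absolute Weil height such questions have a long history. Schanuel \cite{Schanuel} counted the rational points of $\PP^n$, and Schmidt \cite{Schmidt} the points quadratic over $\Q$. Gao \cite{Gao}, Widmer \cite{Widmer} and Guignard \cite{Guignard} treated points of degree $e$ when $n$ is large enough compared with $e$. Masser and Vaaler \cite{MV} settled the case $n=1$, and Barroero \cite{Barroero} its analogue for algebraic integers. For large $e$ these results say little about general points of the plane. Indeed, a single rational line carries about $\cH^{me(e+1)}$ points of degree $e$ and Weil height at most $\cH$, whereas only $\cH^{3me+o(1)}$ general ones are expected.

The conjugates of $\boldsymbol\beta$ form a rational point of the Hilbert scheme
\[
X=\mathrm{Hilb}^e(\PP^2),
\]
a smooth projective variety of dimension $2e$. Counting general points is therefore a case of the conjecture of Batyrev and Manin \cite{BM}. For an ample line bundle $L$, it predicts that outside a thin set there are about $cB^a(\log B)^{b-1}$ rational points with $H_L\leq B$. Here $a$ is the least number for which $K_X+aL$ lies in the effective cone, and $b$ is the codimension of the face containing this class. Extending work of Peyre \cite{Peyre}, Batyrev and Tschinkel \cite{BT} predict that $c$ is a sum of Tamagawa volumes over the fibers of the map defined by $K_X+aL$.

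For $e=2$ and $k=\Q$ the anticanonical height was treated by Le Rudulier \cite{LR}, and the whole ample cone by Kass and Thorne \cite{KT}. See \cite{Manz} for function fields. For $e\leq 4$ the variety $X$ compactifies a homogeneous space of $\mathrm{PGL}_3$, which is the setting of \cite{Equiv}. For $e\geq5$ there is no dense orbit, and we know of no asymptotic formula for any ample height.

We recall some geometry from \cite{ABCH,Hu}. Let $h$ be the class of the subschemes meeting a line, $\Delta$ the prime divisor of non-reduced subschemes, and $\delta=\Delta/2$. Then $h,\delta$ is a basis of the Picard group, $K_X=-3h$, and $th-t'\delta$ is ample exactly when $t>(e-1)t'>0$. Huizenga showed that the effective cone is spanned by $\delta$ and $\mu h-\delta$. The rational number $\mu=\mu(e)$ is the least non-negative slope of a stable bundle $\cE$ on $\PP^2$ with $\chi(\cE)\geq e\operatorname{rk}\cE$.

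We normalize the absolute values $|\cdot|_v$ of $k$ by Haar measure and write $\|\cdot\|_v$ for the maximum norm. Write $L$ as a difference of two line bundles, generated by tuples of sections $\mathbf s$ and $\mathbf s'$. By a \emph{height} for $L$ we mean a function
\begin{equation}\label{height}
H_L(x)=\prod_v u_v(x)\frac{\|\mathbf s(x)\|_v}{\|\mathbf s'(x)\|_v}
\end{equation}
on $X(k)$. Here the $u_v:X(k_v)\to\R_{>0}$ are continuous, semialgebraic for infinite $v$, locally constant for finite $v$, and equal to $1$ for almost all $v$.

\begin{theorem}\label{main}
Let $e\geq2$ and let $k$ be a number field. There is a thin set $\cT\subset X(k)$ with the following property. Let $L=th-t'\delta$ with $t>\mu t'>0$, for instance any ample line bundle, and let $H_L$ be a height for $L$. Then there are $c>0$ and $\eta_L>0$ such that, for $B\geq 2$,
\[
|\{x\in X(k)\setminus\cT: H_L(x)\leq B\}|=cB^{a}+O(B^{a-\eta_L}),\qquad a=\frac{3}{t-\mu t'}.
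\]
The constant $c$ is the convergent sum of Tamagawa volumes \eqref{const}. Every point counted is the set of conjugates of a point of degree $e$ over $k$.
\end{theorem}

The most natural ample heights measure the equations of a point. For $t\geq e$ let $H_t(\boldsymbol\beta)$ be the height of the Pl\"ucker coordinates of the space of forms of degree $t$ over $k$ that vanish at $\boldsymbol\beta$. This is a height for $th-\delta$. For example, $\mu(5)=2$ and $\mu(7)=12/5$. So the number of general quintic points with $H_5\leq B$ is asymptotic to a multiple of $B$, and that of general septic points with $H_7\leq B$ to a multiple of $B^{15/23}$. In these two cases the excluded points of degree $e$ lie in a proper closed subset of $X$.

As in \cite{KT}, we count along a fibration. Ours comes from the resolutions of Huizenga \cite{Hu} and of Coskun, Huizenga and Woolf \cite{CHW}, and its fibers are open subsets of Grassmannians or of moduli spaces of Kronecker modules. On each fiber we count orbits by averaging over a group, in the manner of Bhargava \cite{Bhargava}. The counting principle of Barroero and Widmer \cite{BW} provides uniformity, as it does in \cite{Barroero}. This handles the points whose height with respect to $\mu h-\delta$ is at most a small power of $B$. A single upper bound then disposes of the other points and also forces the sum over the fibers to converge.

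We deduce that upper bound from the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{Alp}, stated below as Theorem \ref{UBL}. Its proof is at present available as a Lean formalization, and we use it as a black box in one place. It is not needed for the lower bound $\gg B^a$, nor for any part of Theorem \ref{main} when $t/t'$ is close enough to $\mu$. We do not obtain an asymptotic formula for the Weil height itself. That is the case $t'=0$, on the boundary of the ample cone, where an extra logarithm is expected.

\section{Counting along a fibration}\label{sect2}

Here we describe the set $\cT$ and the constant $c$, and reduce Theorem \ref{main} to three statements that are proved in the later sections.

The letters $C$ and $\eta$ denote positive exponents that depend only on $e$ and $k$ and may change from line to line. Implied constants may also depend on $H_L$ and $\eps$. We write $(c_v)$ for a family of constants $c_v\geq1$, almost all equal to $1$. Affine varieties come with a fixed closed embedding, and for a point $p$ we put $|p|_v=\max\{1,\|p\|_v\}$ and $H(p)=\prod_v|p|_v$.

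Let $\sigma=(\sigma_i)$ be a basis of $H^0(X,-K_X)$. It defines a morphism which is birational onto its image. By the main theorem of Hacon and Jiang \cite{HJ}, there is a proper closed $W\subset X$ such that $K_{\widetilde Z}-K_X|_{\widetilde Z}$ is pseudo-effective whenever $\widetilde Z$ resolves a subvariety of $X_{\mathbb C}$ not contained in $W$. We may suppose that $W$ is defined over $k$, that it contains $\Delta$, and that $\sigma$ embeds $X\setminus W$.

\begin{proposition}\label{upper}
For every $\eps>0$, the number of $x\in(X\setminus W)(k)$ with $H_{-K_X}(x)\leq B$ is $O(B^{1+\eps})$.
\end{proposition}

Next we recall Kronecker modules from \cite{King}. For positive integers $q,n_1,n_2$ let
\[
V=\Hom(k^{n_1},k^{n_2})^q,\qquad G=(\GL_{n_1}\times\GL_{n_2})/\Gm,\qquad n=\dim V.
\]
A submodule of $w\in V$ is a pair of subspaces over $\overline k$ such that all $q$ maps send the first into the second. We call $w$ stable if the dimensions $(a',b')$ of every proper non-zero submodule satisfy $b'n_1>a'n_2$. The stable locus is a $G$-torsor $\rho:V^s\to F$ over a smooth variety.

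Suppose that $n_1$ and $n_2$ are coprime. Then $F$ is projective, and $w$ is stable if and only if some non-constant semi-invariant is non-zero at $w$. The group $G$ is a direct factor of $\GL_{n_1}\times\GL_{n_2}$, so its torsors are Zariski locally trivial. Its characters form a cyclic group, and $\chi=\det_V$ is the $q$-th power of a generator. If moreover $V\setminus V^s$ has codimension at least $2$, we call $F$ a \emph{Kronecker variety}. It is then a Fano variety of Picard rank $1$ and index $q$, and the sections of $-rK_F$ are the semi-invariants of character $\chi^r$. For $n_1=1$ it is a Grassmannian.

Let $\cT_F\subset F(k)$ be the union of those sets $\rho(V'\cap V^s(k))$ that are thin, where $V'$ runs over the finitely many sums of weight spaces of the diagonal torus of $G$. If $n_1=1$, no proper $V'$ contains a stable point, and $\cT_F$ is empty.

\begin{proposition}\label{fibration}
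There are a smooth affine variety $M$ with trivial canonical bundle, a smooth projective morphism $\pi:Y\to M$, an effective divisor $D$ on $X$, and an open immersion of $U=X\setminus D$ into $Y$, with the following properties.
\begin{enumerate}
\item The class of $D$ is a positive multiple of $\mu h-\delta$, and $-jK_X+D$ is very ample for some $j\geq1$.
\item The set $Y\setminus U$ has codimension at least $2$ in every fiber of $\pi$. It is the common zero locus of the $\sigma_i$, extended to sections of $-K_Y$.
\item There are a Kronecker variety $F$, an affine variety $P$, a smooth surjection $P\to M$ and an isomorphism $P\times_MY\cong P\times F$ over $P$. Either $P=M=\Spec k$, or $n_1=1$.
\item There is an open $X^\circ\subset U\setminus W$ meeting every fiber of $\pi$, such that the $S_e$-torsor of orderings of the $e$ points is irreducible over every geometric fiber of $X^\circ\to M$.
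\item The image $\cM$ of $P(k)$ in $M(k)$ contains $\pi(X^\circ(k))$. Every $y\in\cM$ has a preimage $p\in P(k)$ with $H(p)\ll H(y)^C$.
\end{enumerate}
\end{proposition}

We let $\cT$ consist of the $k$-points of $X\setminus X^\circ$, the subschemes that are reducible over $k$, and, if $P=M=\Spec k$, the points of $X^\circ\cap\cT_F$. This is a thin set.

Let $s_D$ be the canonical section of $D$, and let $\tau$ be a tuple that spans $H^0(X,-jK_X+D)$ and includes all the $\sigma_i^js_D$. On $U$ we identify $s_D$ with $1$ and put
\[
d_v(x)=\frac{\|\tau(x)\|_v}{\|\sigma(x)\|_v^j}\geq1,\qquad d=\prod_vd_v .
\]
On $U(k)$ the function $d$ is a height for $D$. By the definition of $a$ we have $aL=-K_X+\theta D$ for a rational $\theta>0$. Hence, on $U(k)$,
\begin{equation}\label{split}
H_L^a=H_{-K_X}\,d^\theta,\qquad H_{-K_X}=\prod_vu_v\|\sigma\|_v,
\end{equation}
for new functions $u_v$ of the kind allowed in \eqref{height}.

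For $y\in\cM$ let $U_y=U\cap\pi^{-1}(y)$. After trivializing $K_M$, each $\sigma_i^{-1}$ with $\sigma_i|_{U_y}\neq0$ is a rational form of top degree on $U_y$. The measure
\[
\omega_{y,v}=\frac{|\sigma_i|_v}{u_v\|\sigma\|_v\,d_v^{\theta}}\;|\sigma_i^{-1}|_v
\]
on $U_y(k_v)$ does not depend on $i$. It is the measure defined by the metric of $aL$. Let $\A$ be the adele ring of $k$ and $\zeta_k^*$ the residue of $\zeta_k$ at $1$. On $U_y(\A)$ we have the Tamagawa measure
\[
\omega_y=\zeta_k^*\,|\mathrm{disc}\,k|^{-\frac{\dim F}{2}}\prod_{v\mid\infty}\omega_{y,v}\prod_{v\nmid\infty}(1-\Nm v^{-1})\,\omega_{y,v}.
\]
The constant of Theorem \ref{main} is
\begin{equation}\label{const}
c=\frac1q\sum_{y\in\cM}\omega_y(U_y(\A)).
\end{equation}
Each term is positive, and $\cM$ is not empty because $X$ is rational. Let $c(R)$ be the same sum with $U_y(\A)$ replaced by its subset $\{d\leq R\}$. Let $N(B,R)$ be the number of $x\in X(k)\setminus\cT$ with $H_L(x)^a\leq B$ and $d(x)\leq R$.

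\begin{theorem}\label{truncated}
For all $B,R\geq2$ we have $N(B,R)=c(R)B+O(R^CB^{1-\eta})$.
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{main}]
By \eqref{split} and Proposition \ref{upper},
\begin{equation}\label{tail}
0\leq N(B,\infty)-N(B,R)\ll (BR^{-\theta})^{1+\eps}.
\end{equation}
Put $A=(C+1)/\eta$ and $\eps=\theta/(2A)$, and take $B=R^A$. The error in Theorem \ref{truncated} is then $O(B/R)$, both for $R$ and for $2R$. So \eqref{tail} gives
\[
0\leq c(2R)-c(R)\ll R^{-1}+R^{A\eps-\theta}\ll R^{-\theta'},\qquad\theta'=\min\{1,\theta/2\}.
\]
Summing dyadically, we find that $c$ is finite and that $c(R)=c+O(R^{-\theta'})$. Using \eqref{tail} again, we obtain $N(B,\infty)=cB+O(B^{1-\theta'/A})$. It remains to replace $B$ by $B^a$.
\end{proof}

Proposition \ref{upper} is trivial for one large value of $\eps$, and $A$ does not depend on $L$. That value suffices when $\theta\geq 2A\eps$, that is, when $t/t'$ is close to $\mu$. Also, Theorem \ref{truncated} with a fixed large $R$ gives $N(B,\infty)\gg B$ for every $L$. These are the two statements of the introduction that do not need Theorem \ref{UBL}.

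\section{An upper bound}

In this section we prove Proposition \ref{upper}. The slicing argument and the induction follow Ben-Porath \cite{BP}. We apply them to joins in order to reach the exact exponent.

\begin{theorem}[\cite{Alp}; see \cite{BP}, Theorem 2.16]\label{UBL}
For every $r$ there is an $r'$ with the following property. Let $Z\subset\overline\Q^{\,l}$, with $l\leq r$, be defined by polynomials of degree at most $r$. Then $Z\cap\Q^l$ is covered by at most $r'$ irreducible closed subsets of $Z$, defined by polynomials of degree at most $r'$, each of which is a point or a positive-dimensional variety not of general type.
\end{theorem}

\begin{lemma}\label{slices}
Let $f:\mathcal Y\to\mathcal Z$ be a dominant morphism of affine $k$-varieties whose geometric generic fiber is integral and of general type. Then there is a dense open $\mathcal U\subset\mathcal Y$ such that the fibers of $f$ on $\mathcal U(k)$ have bounded cardinality.
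\end{lemma}

\begin{proof}
Fix a large degree bound. Consider the positive-dimensional subvarieties of fibers of $f$ that obey this bound and are not of general type. Their union is constructible, and it is not dense in any fiber of general type (Davidson and Wooley; see \cite[Lemma 2.18]{BP}). Let $\mathcal U$ be the complement of its closure.

Apply Theorem \ref{UBL} to the Weil restriction to $\Q$ of a fiber over a $k$-point. Geometrically this is the product of the $m$ conjugates of the fiber. It suffices to show that a positive-dimensional subvariety $Z$ of bounded degree which meets the product of the conjugates of $\mathcal U$ is of general type. The projection of $Z$ to the first factor is a point or of general type. By induction on the number of factors, so are the components of the general fiber of that projection. We conclude by the additivity of the Kodaira dimension over a base of general type \cite{Viehweg}.
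\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Identify $X\setminus W$ with an open subset of $\sigma(X)\subset\PP^l$. For an irreducible $Z\subset\sigma(X)_{\overline k}$, let $N_Z$ be the number of points of $(X\setminus W)(k)$ on $Z$ of height at most $B$. We show by induction on $\dim Z$ that $N_Z\ll B^{1+\eps}$, uniformly for $Z$ of bounded degree. This is clear in dimension $0$.

We may assume that $Z$ meets $X\setminus W$. We may also assume that it is defined over $k$, since otherwise we can intersect it with a conjugate. Such $Z$ form finitely many families. By Noetherian induction it is enough to treat one family over an integral affine base $\Sigma$, which we are free to shrink.

Let $\widehat Z$ be the affine cone over $Z$. Take $r>2/\eps$ and a general form $f$ of degree $r+2$ in $r(l+1)$ variables over $\OO_k$. For the geometric generic member $Z$, let $\widetilde Z$ be a resolution. Let $A_i$ and $K_i$ be the hyperplane class and the canonical class of the $i$-th factor of $\widetilde Z^r$. The projective bundle $\PP(\bigoplus A_i)$ over $\widetilde Z^r$ is birational to the projectivization of $\widehat Z^r$. Its tautological class $\xi$ is big and base point free, and its canonical class is $-r\xi+\sum(K_i+A_i)$.

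A non-zero level set of $f$ on $\widehat Z^r$ is birational to the cyclic cover of degree $r+2$ of this bundle branched along the smooth divisor $f=0$. The canonical class of the cover is the pullback of $\xi+\sum(K_i+A_i)$, which is big by the choice of $W$. So Lemma \ref{slices} applies to the map given by $f$ from the family of the $\widehat Z^r$ to the affine line over $\Sigma$. After shrinking $\Sigma$, we obtain for each member $Z$ a polynomial $\Phi$ of bounded degree, not identically zero on $\widehat Z^r$, such that $f$ has bounded fibers on the $k$-points of $\widehat Z^r$ with $\Phi\neq0$. Let $\Phi_0$ be a multihomogeneous component of $\Phi$ that is not identically zero on $Z^r$.

Consider the $N_Z^r$ tuples of points counted by $N_Z$. Represent each point by an integral vector all of whose conjugates are $O(B^{1/m})$. If $\Phi_0\neq0$ at a tuple, we can arrange $\Phi\neq0$ by multiplying the $r$ vectors by bounded positive integers. As $f$ then takes $O(B^{r+2})$ values, there are $O(B^{r+2})$ such tuples.

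If $\Phi_0(x_1,\dots,x_r)=0$, let $i$ be the least index such that $\Phi_0(x_1,\dots,x_i,\cdot)$ vanishes on $Z^{r-i}$. Then $x_i$ lies on a proper hypersurface section of $Z$ of bounded degree, determined by $x_1,\dots,x_{i-1}$. The induction hypothesis now gives
\[
N_Z^r\ll B^{r+2}+N_Z^{r-1}B^{1+\eps},
\]
and the claim follows.
\end{proof}

\section{A fibration by Kronecker varieties}

We turn to Proposition \ref{fibration}. The starting point is the following result, which extends \cite{Hu}. Exceptional bundles are obtained from line bundles by mutations, so they are defined over $\Q$.

\begin{theorem}[\cite{CHW}, Propositions 5.3 and 6.3]\label{resolution}
There are exceptional bundles $\cE_1,\cE_2,\cE_3$ on $\PP^2$ and integers $m_1,m_2>0$, $m_3\geq0$ such that the ideal sheaf of a general point of $X$ is the cokernel of an injection $\cA\to\cB$, where either
\[
\cA=\cE_1^{m_1},\ \ \cB=\cE_2^{m_2}\oplus\cE_3^{m_3}\qquad\text{or}\qquad\cA=\cE_3^{m_3}\oplus\cE_1^{m_1},\ \ \cB=\cE_2^{m_2}.
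\]
In the order written, the three bundles form an exceptional collection with increasing slopes, and the slopes of $\cE_1$ and $\cE_2$ differ by at least $1$. A general element of $\Hom(\cE_1^{m_1},\cE_2^{m_2})$ is a stable Kronecker module.
\end{theorem}

Let $\VV=\Hom(\cA,\cB)$, and let $\VV^\circ$ be the open set of maps that are injective on the fibers outside a finite subset of $\PP^2$. If $\cE',\cE''$ are exceptional and the slope of $\cE''$ exceeds that of $\cE'$ by at least $1$, then $\Ext^1(\cE'(1),\cE'')=0$ by a theorem of Dr\'ezet \cite[Theorem 2.5]{Hu}, and $\Ext^2(\cE'(2),\cE'')=0$ by stability. So $\cA^*\otimes\cB$ is $0$-regular, hence globally generated. By \cite[Proposition 2.6]{Hu} it follows that
\begin{equation}\label{codim}
\operatorname{codim}(\VV\setminus\VV^\circ)\geq2.
\end{equation}

The cokernel of $\phi\in\VV^\circ$ is the ideal sheaf of a point of $X$, and this defines a dominant morphism $\VV^\circ\to X$. Since $\Hom(\cB,\cA)=\Ext^1(\cB,\cA)=0$, isomorphisms of cokernels lift uniquely to the resolutions. Thus the fibers are the orbits of $\Gamma=(\Aut\cA\times\Aut\cB)/\Gm$, which acts freely. The ranks of $\cA$ and $\cB$ differ by $1$, so $\gcd(m_1,m_2,m_3)=1$. Hence $\Gamma$ is a direct factor of $\Aut\cA\times\Aut\cB$, and $H^1(k,\Gamma)$ is trivial.

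\begin{proof}[Proof of Proposition \ref{fibration}]
\emph{Construction of $Y$.} Suppose first that $m_3=0$. We take $V=\VV$, so that $G=\Gamma$. Given $\phi\in\VV^\circ$, choose a divisor on $X$ that meets the image of $\VV^\circ$ and misses the image of $\phi$. The closure of its preimage is the zero set of a semi-invariant that is non-zero at $\phi$. So $\VV^\circ\subset V^s$, and $F$ is a Kronecker variety by \eqref{codim}. We put $Y=F$, $Y^\circ=\rho(\VV^\circ)$ and $P=M=\Spec k$.

Now suppose that $m_3>0$. Let $M$ be a dense affine open subset of the moduli space of stable modules in $\Hom(\cE_1^{m_1},\cE_2^{m_2})$, and let $M'$ be its preimage, which is affine. For $\phi'\in M'$ let $\mathcal Q_{\phi'}$ be the cokernel of the induced map
\[
\Hom(\cE_2^{m_2},\cE_3)\to\Hom(\cE_1^{m_1},\cE_3)\quad\text{or}\quad\Hom(\cE_3,\cE_1^{m_1})\to\Hom(\cE_3,\cE_2^{m_2}),
\]
according to the case in Theorem \ref{resolution}. After shrinking $M$, these spaces form a vector bundle $\mathcal Q$ on $M'$, of rank $q$ say.

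An element $\phi\in\VV$ above $\phi'$ determines $m_3$ vectors in $\mathcal Q_{\phi'}$. If they are dependent, then $\cE_3$ is a direct summand of the cokernel or of the kernel of $\phi$, so $\phi\notin\VV^\circ$. By \eqref{codim} this forces $q>m_3$. The Grassmann bundle of $m_3$-dimensional subspaces of $\mathcal Q$ descends, together with its relative anticanonical bundle, to a smooth projective morphism $\pi:Y\to M$. Let $P$ be the frame bundle of $\mathcal Q$, and let $F$ be the Grassmannian with $(n_1,n_2)=(1,m_3)$. The $\phi$ above $M'$ with independent vectors map smoothly onto $Y$, and the fibers are the $\Gamma$-orbits. Let $Y^\circ$ be the image of those that lie in $\VV^\circ$.

In both cases (3) holds, and $Y\setminus Y^\circ$ has codimension at least $2$. The map to $X$ descends to an injective dominant morphism $Y^\circ\to X$, which is an open immersion by Zariski's main theorem. Every point of $Y^\circ(k)$ lifts to $\VV^\circ(k)$, so $\pi(Y^\circ(k))\subset\cM$.

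\emph{The monodromy.} A general complete intersection curve $\gamma$ in a general fiber of $\pi$ lies in $Y^\circ$. Such curves cover a dense subset of $X$, so $\gamma$ is non-negative on the effective cone. It has degree $0$ on every divisor contained in $X\setminus Y^\circ$.

We claim that $\Delta\cap Y^\circ$ dominates $M$, so that $\Delta\cdot\gamma>0$. Otherwise we can shrink $M$ until $\Delta\cap Y^\circ$ is empty. Every prime divisor in $X\setminus Y^\circ$ then has class proportional to $\Delta$. It therefore equals $\Delta$, which is exceptional over $\mathrm{Sym}^e\PP^2$. So $Y^\circ$ has complement of codimension at least $2$ in $\mathrm{Sym}^e\PP^2$ and carries only constant functions. Hence $M$ is a point and $Y^\circ_{\overline k}$ is simply connected, like the Fano variety $F_{\overline k}$. This is absurd, since $X\setminus\Delta$ has an irreducible \'etale $S_e$-cover.

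The monodromy group of this cover on the geometric generic fiber is normal in $S_e$. By the claim it contains a transposition, so it equals $S_e$. Put $X^\circ=Y^\circ\setminus W$. We now shrink $M$ for the last time, so that (4) holds, $K_M$ is trivial, and $Y\setminus Y^\circ$ has codimension at least $2$ in every fiber.

\emph{The divisor $D$.} Let $D$ be the sum of the prime divisors in $X\setminus Y^\circ$. It is not zero, for otherwise $M$ would be a point and $X$ would have Picard rank $1$. Since $D\cdot\gamma=0<\Delta\cdot\gamma$, it spans the edge $\mu h-\delta$ of the effective cone. Replacing $D$ by a multiple gives (1).

The complement of $Y^\circ$ has codimension at least $2$ both in $U$ and in $Y$. The locus $\sigma_i\neq0$ is affine in $U$ by (1), and it is affine in $Y$ because $-K_Y$ is ample over $M$. These two smooth affine varieties agree in codimension $1$, so they are equal. As the $\sigma_i$ have no common zero on $X$, we get the open immersion $U\to Y$ and (2).

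\emph{Small lifts.} It remains to prove the bound in (5), and we may assume that $m_3>0$. We use a shortest vector, in the spirit of \cite{IRS}. Put $l=m_1+m_2$. The conjugation action on $\End(k^l)$ defines a vector bundle on the affine variety $M$. So there are finitely many equivariant morphisms $\vartheta_i:M'\to\End(k^l)$ whose values span $\End(k^l)$ at every point.

Let $y\in\cM$, let $\phi_0\in M'(k)$ be any lift, and put $Q=H(y)$. Using finite multisections over the strata of a stratification of $M$, we find an extension $k'/k$ of bounded degree and a lift $\phi_1\in M'(k')$ of height $\ll Q^C$. By Hilbert's Theorem 90, $\phi_1=g\phi_0$ with $g\in\GL_{m_1}(k')\times\GL_{m_2}(k')$. Consider the Euclidean lattice $\Lambda=g(k^l)\cap\OO_{k'}^l$, of rank $ml$. The components of $\phi_1$, the projections to the two summands, and the $\vartheta_i(\phi_1)=g\vartheta_i(\phi_0)g^{-1}$ all preserve $g(k^l)$. After multiplication by a positive integer $\ll Q^C$, they preserve $\Lambda$ and have operator norm $\ll Q^C$.

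Let $\xi$ be a shortest non-zero vector of $\Lambda$. The $\vartheta_i(\phi_1)\xi$ span $g(k^l)$ over $k$. Hence $g(k^{m_1})$ and $g(k^{m_2})$ have $k$-bases in $\Lambda$ of length $\ll Q^C|\xi|$. Multiplying by an integral basis of $k$ gives a $\Q$-basis of $g(k^l)$ of the same kind. Since $\det\Lambda\gg|\xi|^{ml}$, Cramer's rule shows that vectors of $\Lambda$ of length $\ll Q^C|\xi|$ have coordinates of height $\ll Q^C$. Writing $\phi_1$ in the two $k$-bases, we obtain a lift of $y$ to $M'(k)$ of height $\ll Q^C$. We lift it to $P(k)$ by one of finitely many local sections of $P\to M'$.
\end{proof}

\section{Counting principles}

We need three tools: a count of lattice points, a sieve, and an inequality that controls the cusp. The first is a consequence of \cite[Theorem 1.3]{BW}.

\begin{theorem}\label{counting}
Let $Z$ be a semialgebraic family of bounded subsets $Z_{\mathbf t}$ of $\R^l$, and let $\Lambda_0\subset\R^l$ be a lattice. If $Z_{\mathbf t}$ lies in a cube of side $\cH\geq1$, then every coset of a sublattice $\Lambda\subset\Lambda_0$ of finite index has
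\[
\frac{\Vol(Z_{\mathbf t})}{\det\Lambda}+O(\cH^{l-1})
\]
points in $Z_{\mathbf t}$. The implied constant depends only on $Z$ and $\Lambda_0$.
\end{theorem}

The second is a form of Ekedahl's sieve \cite{Ekedahl}. By the size of an algebraic number we mean the largest modulus of its conjugates.

\begin{lemma}\label{sieve}
Let $f_1,\dots,f_l\in\OO_k[x_1,\dots,x_n]$ be forms of a fixed positive degree, with coefficients of size at most $Q$, whose common zero set has codimension at least $2$. Let $\cH,E\geq1$. The number of $w\in\OO_k^n$ of size at most $\cH$ for which a squarefree ideal of norm greater than $E$ divides all the $f_i(w)$ is
\[
\ll Q^C\cH^{mn+\eps}(E^{-1}+\cH^{-m}).
\]
\end{lemma}

\begin{proof}
Choose two coprime linear combinations $f,f'$ of the $f_i$ with bounded integer coefficients. After a bounded unimodular change of variables, the leading coefficient of $f$ in $x_n$ is a non-zero constant. The resultant of $f$ and $f'$ with respect to $x_n$ is a non-zero polynomial in the other variables, and it vanishes for $O(\cH^{mn-m})$ of the $w$.

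Fix $w_1,\dots,w_{n-1}$ at which it does not vanish. The squarefree ideal $\fe$ divides its value, which leaves $O((Q\cH)^\eps)$ choices. For each of them $w_n$ lies in $O(Q^C\cH^\eps)$ classes modulo $\fe$, and each class has $O(\cH^m/E+1)$ elements of size at most $\cH$.
\end{proof}

For the third, let $\mathfrak a$ be the real span of the cocharacters of the diagonal torus of $G$. For $s\in\mathfrak a$ put
\[
\ell(s)=\sum_\alpha\max\{-\alpha(s),0\},\qquad\ell'(s)=\sum_\lambda\max\{-\lambda(s),0\},
\]
where $\alpha$ runs over the roots of $G$ and $\lambda$ over the weights of $V$, with multiplicity. Let $s_0$ be the central cocharacter with $\lambda(s_0)=1$ for all $\lambda$. Then $\ell$ is a norm on $\mathfrak a/\R s_0$. We write $V_{\geq0}$, $V_0$, $V_{<0}$ and $\mathfrak g_{<0}$ for the sums of weight spaces and root spaces on which $s$ has the indicated sign.

\begin{lemma}\label{cusp}
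There is a $\kappa\in(0,1)$ such that $\ell'(s)\leq(1-\kappa)\ell(s)$ whenever $\rho(V_{\geq0}\cap V^s(k))$ is not thin.
\end{lemma}

\begin{proof}
The $s$ satisfying the hypothesis form a finite union of closed rational polyhedral cones. Subdivide them so that $\ell$ and $\ell'$ become linear, and consider the generators. It then suffices to show, for a cocharacter $s$, that $\ell'(s)\leq\ell(s)$, with equality only if $s$ is central.

Let $G_{\geq0}$ be the parabolic subgroup of $s$ and $G_0$ its Levi factor. Consider
\[
\Psi:G\times^{G_{\geq0}}V_{\geq0}\longrightarrow V.
\]
Over $V^s$ this is the pullback of $(V_{\geq0}\cap V^s)/G_{\geq0}\to F$. By hypothesis, therefore, $\Psi$ is dominant, and it is birational if it is generically finite.

Dominance means that $\mathfrak g_{<0}\to V_{<0}$, $\xi\mapsto(\xi w)_{<0}$, is surjective for general $w\in V_{\geq0}$. Let $J(w)$ be a non-zero maximal minor, formed with a set $I$ of roots. As a polynomial on $V_{\geq0}$, it is homogeneous under $s$ of weight
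\[
\sum_{\alpha\in I}|\alpha(s)|-\ell'(s).
\]
This weight cannot be negative, so $\ell'(s)\leq\ell(s)$.

Suppose that equality holds and $s\neq0$. Then $I$ consists of all the roots in $\mathfrak g_{<0}$, and $J(w)$ depends only on the component $w_0\in V_0$. So $\Psi$ is birational. It is \'etale where $J\neq0$, and hence an open immersion there.

We claim that $G_0$ has a dense orbit in $V_0$. If not, Rosenlicht's theorem gives a $G_0$-stable hypersurface $Z_0\subset V_0$ that meets $\{J\neq0\}$. The closure of the image under $\Psi$ of the locus $\{J\neq0,\ w_0\in Z_0\}$ is a $G$-stable hypersurface, so it is defined by a non-constant semi-invariant. This semi-invariant is non-zero at every $w_0\in V_0\setminus Z_0$ with $J(w_0)\neq0$. Such a point is stable and fixed by $s$, which is impossible.

Lift $s$ to gradings of $k^{n_1}$ and $k^{n_2}$. Let $\gamma_i=(a_i,b_i)$, for $1\leq i\leq r$, be the non-zero pairs of dimensions of the graded pieces, in order of decreasing weight. We have $r\geq2$. Put
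\[
\langle\gamma_i,\gamma_j\rangle=a_ia_j+b_ib_j-qa_ib_j.
\]
The dense orbit gives $\langle\gamma_i,\gamma_i\rangle\geq1$. At a general $w_0\in V_0$, the bijection $\mathfrak g_{<0}\to V_{<0}$ is a direct sum over the pairs $i<j$, so $\langle\gamma_i,\gamma_j\rangle=0$ for $i<j$. The Gram matrix is thus invertible, and $r=2$. From $\langle\gamma_1,\gamma_2\rangle=0$ we get
\[
b_2\langle\gamma_1,\gamma_1\rangle=a_1(a_1b_2-a_2b_1).
\]
Every element of $V_{\geq0}$ has a submodule of dimensions $\gamma_1$, and some element is stable, so $a_1b_2-a_2b_1<0$. Hence $a_1=b_2=0$, which says that $s$ is central.
\end{proof}

\section{A semialgebraic family}

We now lift the problem on one fiber to the vector space $V$. Let $\psi:P\times V^s\to Y$ be the morphism given by Proposition \ref{fibration}(3). The tuples $\sigma$ and $\tau$ pull back to tuples $\sigma(p,w)$ and $\tau(p,w)$ of regular functions on $P\times V$, which are semi-invariants in $w$ of characters $\chi$ and $\chi^j$. For every $p$, the zero set of $\sigma(p,\cdot)$ has codimension at least $2$, and its complement is the preimage of $U$.

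Fix $p\in P(k)$. For $w\in V(k_v)$ with $\sigma(p,w)\neq0$, put $x=\psi(p,w)$ and
\[
d_v(w)=d_v(x),\qquad H_v(w)=u_v(x)\,\|\sigma(p,w)\|_v\,d_v(x)^\theta .
\]
If $\sigma(p,w)=0$ we put $d_v(w)=\infty$. The function $d_v$ is $G(k_v)$-invariant, and $H_v(gw)=|\chi(g)|_vH_v(w)$.

Next we choose relatively compact sets $\cK_v\subset V^s(k_v)$ and $\Omega_v\subset G(k_v)$ such that
\begin{equation}\label{section}
\{g:gw\in\cK_v\}\text{ is a translate of }\Omega_v\text{ for every }w\in V^s(k_v).
\end{equation}
For almost all $v$ we can take $\cK_v=V^s(\OO_v)$ and $\Omega_v=G(\OO_v)$. For the other $v$ we let $\cK_v$ be $\Omega_v$ times the image of a section of $V^s(k_v)\to F(k_v)$. If $v$ is finite, we take a continuous section and $\Omega_v=G(\OO_v)$, so that $\cK_v$ is compact and open. If $v$ is infinite, we take a semialgebraic section with relatively compact image and a compact semialgebraic $\Omega_v$ of positive measure. Put $\cK=\prod\cK_v$ and $\Omega=\prod\Omega_v$.

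\begin{lemma}\label{local}
For $x\in U(k_v)$ we have $|\pi(x)|_v\leq c_vd_v(x)^C$. For $w\in\cK_v$ we have
\[
\|\sigma(p,w)\|_v^{\pm1}\leq c_v(|p|_vd_v(w))^C.
\]
\end{lemma}

\begin{proof}
A section $f$ of $-rK_X$ on $U$ extends to a section of $-rK_X+CD$ on $X$, and so $|f|_v\leq c_v\|\sigma\|_v^rd_v^C$. The case $r=0$ gives the first claim. The upper bound for $\|\sigma(p,w)\|_v$ is clear.

For the lower bound, choose sections $f_i$ of some $-rK_F$ without common zero. Then $\max_i|f_i(w)|_v\geq c_v^{-1}$ on $\cK_v$. By flat base change from $M$ to $P$, each $f_i$ is a $k[P]$-linear combination of pullbacks of elements of $H^0(Y,-rK_Y)=H^0(U,-rK_X)$. Therefore $|f_i(w)|_v\leq c_v|p|_v^C\|\sigma(p,w)\|_v^rd_v(w)^C$.
\end{proof}

For $s\in\mathfrak a$, let $\mathbf t(s)$ be the diagonal element of $G(\A)$ that is trivial at the finite places and on which each character $\lambda$ takes the value $\exp(-\lambda(s)/m)$ at every infinite place. Reduction theory \cite{Borel} provides a compact set $\cC\subset G(\A)$ with the following property. If $f$ is measurable on $G(\A)/G(k)$ and $|f|\leq f^*(s)$ on $\cC\mathbf t(s)$ for all $s$, then
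\begin{equation}\label{siegel}
\int_{G(\A)/G(k)}|f|\,dg\ll\int_{\mathfrak a}f^*(s)\exp(-\ell(s))\,ds.
\end{equation}

Let $S$ be a finite set of places containing the infinite ones. We take it so large that all our varieties, maps and sections spread out over the $S$-integers. We also require, for $v\notin S$, that $u_v=c_v=1$, that $\cK_v=V^s(\OO_v)$, and that $\cC$ projects into $G(\OO_v)$. By Proposition \ref{fibration}(2) and (4) and the Lang--Weil estimates, we may further assume the following for all $v\notin S$ and all $\overline p\in P(\mathbb F_v)$.
\begin{itemize}
\item[(S1)] The zero set of $\sigma(\overline p,\cdot)$ contains the complement of $V^s$, and it makes up a proportion at most $\Nm v^{-3/2}$ of $V(\mathbb F_v)$.
\item[(S2)] For a proportion at least $1/(2e)$ of the $\overline w\in V(\mathbb F_v)$, the point $\psi(\overline p,\overline w)$ lies in $X^\circ$ and its Frobenius is an $e$-cycle.
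\end{itemize}

Now let $R\geq2$ and suppose that $H(p)\ll R^C$. For $T>0$ put
\[
\cS(T)=\Big\{w\in\cK:\prod_vd_v(w_v)\leq R,\ \prod_vH_v(w_v)\leq T\Big\}.
\]
For $g\in G(\A)$, let $\nu(g,T)$ be the number of $w\in V(k)$ with $gw\in\cS(T)$ and $\psi(p,w)\notin\cT$. We normalize volumes on $V(\A)$ so that $V(\A)/V(k)$ has volume $1$.

\begin{lemma}\label{estimate}
Let $g\in\cC\mathbf t(s)$ and $z=\exp\chi(s)$. Then
\[
\nu(g,T)-\frac{\Vol\cS(T)}{|\chi(g)|}\ll R^Cz^{1-\eta}\exp\big((1-\tfrac\kappa2)\ell(s)\big).
\]
\end{lemma}

\begin{proof}
We have $|\chi(g)|^{-1}\asymp z$. If $gw\in\cK$, then $w$ lies in a fixed lattice of $S$-integral vectors, and its coordinates of weight $\lambda$ have size $\ll\exp(\lambda(s)/m)$. So there are $\ll z\exp\ell'(s)$ such $w$. Moreover, a coordinate vanishes if $\lambda(s)<-C_0$, for a certain constant $C_0$. If $\nu(g,T)\neq0$, then by the definition of $\cT_F$ we can apply Lemma \ref{cusp} to $s+C_0s_0$. Thus both terms on the left-hand side are
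\begin{equation}\label{crude}
\ll z\exp((1-\kappa)\ell(s)).
\end{equation}
This suffices for $z\leq1$. For $z\geq1$ we put $Q=R\exp\ell(s)$ and show that the left-hand side is also
\begin{equation}\label{fine}
\ll Q^Cz^{1-\eta}.
\end{equation}
The lemma then follows by taking a geometric mean of the two bounds, with a small weight on \eqref{fine}.

All relevant $w$ have size at most $\cH$, where $\cH\asymp Q^Cz^{1/(mn)}$. Let $S_p$ be the union of $S$ and the places with $|p|_v>1$. It has $O(\log R)$ elements.

\emph{The thin set.} We first check that $O(\cH^{mn-\eta})$ of these $w$ have $\psi(p,w)\in\cT$, so that we may drop that condition. Those mapping outside $X^\circ$ lie on a hypersurface of bounded degree. Those mapping to $\cT_F$ lie in a fixed thin subset of $V(k)$, to which Cohen's theorem \cite[\S13.1]{Serre} applies. Those giving reducible subschemes avoid a proportion $1/(2e)$ of the residue classes modulo every $v\notin S_p$, by (S2). For them we use the large sieve \cite[\S12.1]{Serre} with the places $v\notin S_p$ of norm at most $\cH^{1/2}$, of which there are $\gg\cH^{1/3}$.

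\emph{A partition.} For $w\in\cS(T)$, define the fractional ideal $\fb$ by $|\fb|_v=\|\sigma(p,w_v)\|_v$ for finite $v$. By Lemma \ref{local}, its numerator and denominator have norm $\ll R^C$. Fix one of the $O(R^C)$ possible ideals, and let $S'$ be the union of $S_p$ and the support of $\fb$.

For $v\notin S'$ the condition on $w_v$ is, by (S1), that $w_v\in V(\OO_v)$ and $\sigma(p,w_v)\not\equiv0$ modulo $v$. In that case $d_v=H_v=1$. For finite $v\in S'$, suppose that $w_v$ is moved by at most
\[
c_v^{-1}\big(\Nm v\,|p|_v\max\{|\fb|_v,|\fb|_v^{-1}\}\big)^{-C}.
\]
Then it stays in $\cK_v$. The vectors $\sigma(p,w_v)$ and $\tau(p,w_v)$ change by a small fraction of their norms, because $\|\tau\|_v\geq\|\sigma\|_v^j$. As $\tau$ embeds $X$, none of $\|\sigma\|_v$, $d_v$ and $u_v$ changes.

It follows that $\cS(T)$ is a disjoint union of $O(R^C)$ sets of the form
\begin{equation}\label{piece}
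\cS_\infty\times\prod_{v\in S',\,v\nmid\infty}(\text{a ball})\times\prod_{v\notin S'}\{w_v\in V(\OO_v):\sigma(p,w_v)\not\equiv0\}.
\end{equation}
Here $\cS_\infty$ is the subset of $\prod_{v\mid\infty}\cK_v$ on which $\prod_{v\mid\infty}d_v\leq R'$ and $\prod_{v\mid\infty}H_v\leq T'$, for certain $R'$ and $T'$. Since $\theta$ is rational, the sets $g_\infty^{-1}\cS_\infty$ belong to a single semialgebraic family, with parameters $p$, $R'$, $T'$ and $g_\infty$.

\emph{The count.} Fix one set \eqref{piece}. Let $\fe$ be a squarefree ideal prime to $S'$, and let $\varrho(\fe)\leq\Nm\fe^{-3/2}$ be the proportion of classes modulo $\fe$ on which $\sigma(p,\cdot)$ vanishes. Consider the $w\in V(k)$ that are integral outside $S'$, are such that $gw$ satisfies the conditions \eqref{piece} at $S'$, and have $\sigma(p,w)\equiv0$ modulo $\fe$. By Theorem \ref{counting} their number is
\[
\varrho(\fe)\mathcal V+O(\Nm\fe^{\,n}\cH^{mn-1}).
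\]
Here $\mathcal V\ll z$, and $\mathcal V\prod_{v\notin S'}(1-\varrho(v))$ is $|\chi(g)|^{-1}$ times the volume of \eqref{piece}.

We apply inclusion and exclusion over the $\fe$ of norm at most $E$. Completing the sum in the main term costs $O(zE^{-1/2})$. The truncated sum gives the right weight to each $w$, with two exceptions. The $O(\cH^{mn-m})$ vectors with $\sigma(p,w)=0$ get weight $O(E)$. The other exceptions are counted by Lemma \ref{sieve}, after clearing denominators, and get weight $O((Qz)^\eps)$ by the divisor bound. The total error is
\[
\ll Q^Cz^{1+\eps}\big(E^Cz^{-1/(mn)}+E^{-1/2}\big).
\]
Taking for $E$ a small power of $z$ and summing over the sets \eqref{piece}, we obtain \eqref{fine}.
\end{proof}

\section{Proof of Theorem \ref{truncated}}

By Proposition \ref{fibration}(5), every point counted by $N(B,R)$ lies above some $y\in\cM$. By Lemma \ref{local}, only the $y$ with $H(y)\ll R^C$ contribute to $N(B,R)$ or to $c(R)$, and there are $O(R^C)$ of them. Fix such a $y$, choose a preimage $p\in P(k)$ with $H(p)\ll R^C$, and let $N_y(B,R)$ be the contribution of the fiber above $y$.

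We give $G(\A)$ its Tamagawa measure, with the convergence factors $(1-\Nm v^{-1})^{-1}$ and the normalizing factor $1/\zeta_k^*$. The rational points $x=\psi(p,w)$ of the fiber correspond to the orbits of $G(k)$ on $V^s(k)$, and the action is free. For $x\in U_y(k)$ and $g\in G(\A)$, the product formula and \eqref{split} give
\[
\prod_vd_v(g_vw)=d(x),\qquad\prod_vH_v(g_vw)=|\chi(g)|\,H_L(x)^a.
\]
Unfolding the integral and using \eqref{section}, we find that
\[
N_y(B,R)=\frac1{\Vol\Omega}\int_{G(\A)/G(k)}\nu\big(g,B|\chi(g)|\big)\,dg.
\]

We insert Lemma \ref{estimate}. By Lemma \ref{local}, the set $\cS(T)$ is empty unless $T\gg R^{-C}$, so only the range $z\ll R^CB$ matters. Write $\mathfrak a=\R s_0\oplus\ker\chi$ and recall that $\ell$ is a norm on the second summand. By \eqref{siegel} the error is
\[
\ll R^C\int_{z\ll R^CB}z^{1-\eta}\,\frac{dz}z\int_{\ker\chi}\exp\big(-\tfrac\kappa2\ell(s)\big)\,ds\ll R^CB^{1-\eta}.
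\]

The group $G$ is an extension of $\Gm$ by $\mathrm{SL}_{n_1}\times\mathrm{SL}_{n_2}$, so its Tamagawa number is $1$ (see \cite{Weil}). As $\chi$ is the $q$-th power of a generating character, $|\chi|$ pushes the measure of $G(\A)/G(k)$ forward to $d\xi/(q\xi)$ on $\R_{>0}$. The main term is therefore
\[
\frac1{q\Vol\Omega}\int_0^\infty\Vol\cS(B\xi)\,\frac{d\xi}{\xi^2}=\frac B{q\Vol\Omega}\int_{\cS(\infty)}\frac{dw}{\prod_vH_v(w_v)}.
\]

Up to a factor in $k^*$, the $G$-invariant form $dw/\sigma_i(p,w)$ is the product of an invariant form on $G$ and the form $\sigma_i^{-1}$ on $U_y$. By \eqref{section}, the measure $dw_v/H_v(w_v)$ on $\cK_v$ thus pushes forward to $\omega_{y,v}$ times the volume of $\Omega_v$ for the invariant form, up to factors whose product is $1$. Dividing by $\Vol\Omega$ removes these local volumes and leaves exactly the normalization of $\omega_y$. Hence
\[
N_y(B,R)=\frac Bq\,\omega_y\big(\{x\in U_y(\A):d(x)\leq R\}\big)+O(R^CB^{1-\eta}).
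\]
Summing over $y$ proves Theorem \ref{truncated}, and with it Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{Alp} L. Alp\"oge et al., \emph{Uniform Bombieri--Lang}, Lean formalization, 2026.

\bibitem{ABCH} D. Arcara, A. Bertram, I. Coskun and J. Huizenga, \emph{The minimal model program for the Hilbert scheme of points on $\PP^2$ and Bridgeland stability}, Adv. Math. \textbf{235} (2013).

\bibitem{Barroero} F. Barroero, \emph{Counting algebraic integers of fixed degree and bounded height}, Monatsh. Math. \textbf{175} (2014).

\bibitem{BW} F. Barroero and M. Widmer, \emph{Counting lattice points and o-minimal structures}, Int. Math. Res. Not. (2014).

\bibitem{BM} V. V. Batyrev and Yu. I. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. \textbf{286} (1990).

\bibitem{BT} V. V. Batyrev and Yu. Tschinkel, \emph{Tamagawa numbers of polarized algebraic varieties}, Ast\'erisque \textbf{251} (1998).

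\bibitem{BP} O. Ben-Porath, \emph{Enumerative Galois theory via uniform Bombieri--Lang}, arXiv:2612.46628.

\bibitem{Bhargava} M. Bhargava, \emph{The density of discriminants of quintic rings and fields}, Ann. of Math. \textbf{172} (2010).

\bibitem{Borel} A. Borel, \emph{Some finiteness properties of adele groups over number fields}, Publ. Math. IH\'ES \textbf{16} (1963).

\bibitem{CHW} I. Coskun, J. Huizenga and M. Woolf, \emph{The effective cone of the moduli space of sheaves on the plane}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem{Ekedahl} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991).

\bibitem{Gao} X. Gao, \emph{On Northcott's theorem}, Ph.D. thesis, University of Colorado, 1995.

\bibitem{Guignard} Q. Guignard, \emph{Counting algebraic points of bounded height on projective spaces}, J. Number Theory \textbf{170} (2017).

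\bibitem{HJ} C. D. Hacon and C. Jiang, \emph{On Fujita invariants of subvarieties of a uniruled variety}, Algebr. Geom. \textbf{4} (2017).

\bibitem{Hu} J. Huizenga, \emph{Effective divisors on the Hilbert scheme of points in the plane and interpolation for stable bundles}, J. Algebraic Geom. \textbf{25} (2016); numbering as in arXiv:1210.6576.

\bibitem{IRS} G. Ivanyos, L. R\'onyai and J. Schicho, \emph{Splitting full matrix algebras over algebraic number fields}, J. Algebra \textbf{354} (2012).

\bibitem{KT} J. L. Kass and F. Thorne, \emph{What is the height of two points in the plane?}, arXiv:2209.13030.

\bibitem{King} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. \textbf{45} (1994).

\bibitem{LR} C. Le Rudulier, \emph{Points alg\'ebriques de hauteur born\'ee}, Ph.D. thesis, Universit\'e de Rennes 1, 2014.

\bibitem{Equiv} \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

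\bibitem{Manz} A. M\^anz\u a\c teanu, \emph{Counting points on $\mathrm{Hilb}^m\PP^2$ over function fields}, arXiv:1905.04772.

\bibitem{MV} D. Masser and J. D. Vaaler, \emph{Counting algebraic numbers with large height II}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{Peyre} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995).

\bibitem{Schanuel} S. H. Schanuel, \emph{Heights in number fields}, Bull. Soc. Math. France \textbf{107} (1979).

\bibitem{Schmidt} W. M. Schmidt, \emph{Northcott's theorem on heights II. The quadratic case}, Acta Arith. \textbf{70} (1995).

\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem{Viehweg} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983).

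\bibitem{Weil} A. Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.

\bibitem{Widmer} M. Widmer, \emph{Counting points of fixed degree and bounded height}, Acta Arith. \textbf{140} (2009).

\end{thebibliography}

\end{document}
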